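\documentclass[12pt,a4paper]{article}
\usepackage[UKenglish]{babel}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\polylog}{polylog}

\begin{document}

\title{Euclidean Minimum Spanning Trees\\ in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P$ be a set of $n$ points in $\RR^3$ whose largest and smallest
distances differ by a factor of at most $\Phi$. We show that an exact
Euclidean minimum spanning tree of $P$ can be computed deterministically
in $\OO(n\polylog\Phi)$ time. The same bound holds for bichromatic closest
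pairs and for shortest path trees in unweighted unit ball graphs. For
integer coordinates with $\polylog n$ bits this is $\OO(n\polylog n)$,
while the previous best bounds are roughly $\OO(n^{4/3})$.
\end{abstract}

\section{Introduction}

A set $P$ of $n$ points in Euclidean space determines a complete graph in
which the edge $pq$ has weight $\|p-q\|$. A minimum spanning tree of this
graph is a \emph{Euclidean minimum spanning tree} of $P$. In the plane it
can be extracted from the Delaunay triangulation in $\OO(n\log n)$
time~\cite{sh-75}. Whether one can come close to this bound in higher
dimensions is Problem~5 of The Open Problems Project~\cite{topp}. Our
subject is the first open case, $\RR^3$, where the Delaunay triangulation
can have quadratic size.

Two other problems are closely related. In the \emph{bichromatic closest
pair} problem, $P$ is divided into red points $R$ and blue points $B$, and
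we want the closest pair in $R\times B$. In the \emph{unit ball emptiness}
problem we only have to decide whether that pair is at distance at most
$1$. The \emph{spread} of $P$ is the ratio of the largest to the smallest
distance in $P$, and $\Phi\ge2$ denotes an upper bound on it. Points with
$w$-bit integer coordinates have spread $\OO(2^w)$. Arithmetic operations
and comparisons have unit cost.

Yao~\cite{yao-82} gave the first subquadratic algorithm for minimum
spanning trees in $\RR^3$. Agarwal, Edelsbrunner, Schwarzkopf and
Welzl~\cite{aesw-91} obtained $\OO((n\log n)^{4/3})$ expected time, also
for bichromatic closest pairs, and Chan and Zheng~\cite{cz-22} removed the
logarithmic factors. To our knowledge the exponent $4/3$ has not been
improved since 1991, even for unit ball emptiness with polynomially
bounded integer coordinates. It has been suspected to be optimal.
Erickson~\cite{erickson-95} studies reductions among problems with this
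running time, and Gan and Tao~\cite{gt-15} use unit ball emptiness as
evidence that DBSCAN clustering in $\RR^3$ needs $\Omega(n^{4/3})$ time.

We solve all three problems exactly in $\OO(n\polylog\Phi)$ time, with
deterministic algorithms. This gives a positive answer in $\RR^3$ for all
inputs whose coordinates have polylogarithmically many bits, and for all
real inputs of quasi-polynomial spread. The result has two limitations.
It gives no improvement when the spread is exponential in $n$, and the
exponent of the logarithm is a large absolute constant that we have not
tried to reduce.

One step of our algorithm resembles an idea of Cabello and Jej\v{c}i\v{c}~\cite{cj-15}
for shortest paths in unit disk graphs. They look for edges with a
bichromatic data structure that answers an easier question, and that may
therefore return a pair which is not an edge. Such an answer is paid for
by deleting a point from the structure. Our easier question is a
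halfspace query in $\RR^3$. For red points in a cube of side $\delta$ and
blue points in a cube of side $\theta$, it agrees with the unit distance
test up to an error of $\OO(\delta^2\theta^2)$. A point that takes part in
an inconclusive answer is deleted from the structure of that pair of
cubes. Unlike in~\cite{cj-15}, it then returns in the structures of
smaller cubes, and most of our work goes into bounding how often this
happens.

That bound is a statement about pairs that are almost closest.
Edelsbrunner and Sharir~\cite{es-91} showed that $n$ points in $\RR^3$
have $\OO(n^{4/3})$ bichromatic closest pairs. We prove a bound of
$\OO(n\polylog\Phi)$, in a form that tolerates small errors.

Our method also carries the unweighted result of~\cite{cj-15} from the
plane to space. For intersection graphs of balls in $\RR^3$, Katz, Saban
and Sharir~\cite{kss-25} perform breadth-first search in roughly
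$\OO(n^{4/3})$ time. For unit balls we obtain $\OO(n\polylog\Phi)$.

The spread has been used before in this setting. Erickson showed that
Delaunay triangulations in $\RR^3$ have size
$\OO(\Phi^3)$~\cite{erickson-05}. This is below $n^{4/3}$ only when $\Phi$
is below $n^{4/9}$, and the size can be quadratic already for
$\Phi=\OO(n)$~\cite{erickson-03}. The union of $n$ unit balls can also
have quadratic complexity~\cite{bd-99}. We construct neither of these
objects.

\paragraph{Organization} Section~\ref{sec:pairs} bounds the number of
almost closest pairs. Section~\ref{sec:search} gives the search algorithm,
and Section~\ref{sec:trees} applies it to closest pairs, spanning trees
and shortest paths. Some questions are collected at the end.

\section{Almost closest pairs}
\label{sec:pairs}

This section is purely combinatorial. Let $\eps>0$ be a small absolute
constant such that $1/\eps$ is an integer, and let
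\[
  F(r,b)=\|r-b\|^2-1 .
\]
For any four points we have
\begin{equation}\label{eq:four}
  F(r',b')-F(r',b)-F(r,b')+F(r,b)=-2\ip{r'-r}{b'-b}.
\end{equation}
Let $G$ be a bipartite graph between a set $R$ of red points and a set $B$
of blue points in $\RR^3$, with $n$ vertices in total, and let $L\ge2$. We
say that $G$ is \emph{$L$-tight} if there are $\delta,\theta\in[2^{-L},1]$
with the following properties.
\begin{itemize}
\item[(T1)] Each of $R$ and $B$ has diameter at most $\eps$, and
  $F(r,b)\ge0$ for all $(r,b)\in R\times B$.
\item[(T2)] Distinct neighbours of a blue vertex are at distance at least
  $\delta$, and distinct neighbours of a red vertex are at distance at
  least $\theta$.
\item[(T3)] Every edge $rb$ has $F(r,b)\le\eps\delta^2\theta^2$.
\end{itemize}
Throughout the section $G$ is $L$-tight, and our aim is to show that it is
sparse. The plan is as follows. After discarding some edges, the value of
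$F$ on the two ends of any path with three edges is determined up to a
constant factor. This rules out a walk with five edges that nearly closes
into a cycle of length four. A counting argument then shows that a graph
without such a walk has few edges.

In the proofs of Lemmas~\ref{le:path} and~\ref{le:spiral} the constants
hidden in the $\OO$-notation do not depend on $\eps$, and $\eps$ is chosen
small enough for these two proofs. Elsewhere the constants may depend on
$\eps$.

For an edge $rb$, let $\alpha(rb)$ be the smallest number such that $b$
has two neighbours $r_+,r_-\ne r$ within distance $\alpha(rb)$ of $r$ with
$\angle r_+rr_-\ge2\pi/3$. If there are no such neighbours we set
$\alpha(rb)=\infty$. We define $\beta(rb)$ in the same way with the
colours exchanged. Both values always refer to $G$, also when we pass to
a subgraph.

\begin{lemma}\label{le:path}
Let $r'brb'$ be a path in $G$, and set $x=\|r'-r\|$ and $y=\|b'-b\|$. If
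$\alpha(rb)\le\eps x$ and $\beta(rb)\le\eps y$, then
\begin{equation}\label{eq:path}
  \tfrac13\,x^2y^2\le F(r',b')\le x^2y^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $u=(b-r)/\|b-r\|$, and write $\bar v$ for the projection of a vector
$v$ onto the plane orthogonal to $u$. Take any neighbour $r+\xi\ne r$ of
$b$ and any neighbour $b+\zeta\ne b$ of $r$. Then
$\|\xi\|,\|\zeta\|\le\eps$, and by (T2) and (T3) the value of $F$ on every
edge is at most $\eps\|\xi\|^2\|\zeta\|^2$. The identities
\begin{align*}
  F(r+\xi,b)-F(r,b)&=\|\xi\|^2-2\ip{\xi}{b-r},\\
  F(r,b+\zeta)-F(r,b)&=\|\zeta\|^2+2\ip{\zeta}{b-r}
\end{align*}
therefore give
\begin{equation}\label{eq:vertical}
  \ip{\xi}{u}=\bigl(\tfrac12+\OO(\eps)\bigr)\|\xi\|^2,\qquad
  \ip{\zeta}{u}=-\bigl(\tfrac12+\OO(\eps)\bigr)\|\zeta\|^2 .
\end{equation}
In particular, projecting $\xi$ or $\zeta$ changes its direction by
$\OO(\eps)$ and its length by a factor $1+\OO(\eps)$. From \eqref{eq:four}
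and \eqref{eq:vertical} we get
\begin{equation}\label{eq:local}
  F(r+\xi,b+\zeta)
  =\bigl(\tfrac12+\OO(\eps)\bigr)\|\xi\|^2\|\zeta\|^2
   -2\ip{\bar\xi}{\bar\zeta}.
\end{equation}
The left side is nonnegative by (T1). Hence the angle between $\bar\xi$
and $\bar\zeta$ is at least $\pi/2-\OO(\|\xi\|\,\|\zeta\|)$.

From now on let $\xi=r'-r$ and $\zeta=b'-b$. Let $r+\xi_\pm$ and
$b+\zeta_\pm$ be the neighbours that define $\alpha(rb)$ and $\beta(rb)$.
By the previous paragraph there is a positive $\omega=\OO(\eps xy)$ such
that each of $\bar\xi,\bar\xi_+,\bar\xi_-$ makes an angle of at least
$\pi/2-\omega$ with each of $\bar\zeta,\bar\zeta_+,\bar\zeta_-$, except
possibly for the pair $\bar\xi,\bar\zeta$.

The directions of $\bar\xi_\pm$ and $\bar\zeta_\pm$ cut the unit circle
into four arcs. The two kinds of directions alternate, because otherwise
the arcs would have total length at least
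$2\cdot2\pi/3+2\cdot\pi/2-\OO(\eps)>2\pi$. Thus each arc has length at
least $\pi/2-\omega$, and therefore at most $\pi/2+3\omega$.

The direction of $\bar\xi$ lies on one of the two arcs joining
$\bar\zeta_+$ to $\bar\zeta_-$. This arc has length at most $\pi+2\omega$
and contains one of $\bar\xi_\pm$. Both directions are at least
$\pi/2-\omega$ away from each end of the arc, so they are within $4\omega$
of each other. In the same way $\bar\zeta$ is within $4\omega$ of one of
$\bar\zeta_\pm$. It follows that the angle between $\bar\xi$ and
$\bar\zeta$ differs from $\pi/2$ by at most $11\omega$. Hence
$|\ip{\bar\xi}{\bar\zeta}|=\OO(\eps x^2y^2)$, and \eqref{eq:local} gives
$F(r',b')=(\frac12+\OO(\eps))x^2y^2$.
\end{proof}

\begin{lemma}\label{le:subgraph}
The graph $G$ has a subgraph $H$ such that
$|E(G)|=\OO(n+L^2|E(H)|)$ and every path $r'brb'$ of $H$
satisfies~\eqref{eq:path}.
\end{lemma}

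\begin{proof}
There is a constant $C_0$ such that any set of more than $C_0$ points in
$\RR^3$ spans an angle of at least $2\pi/3$. This is well known; see
Erd\H{o}s and F\"uredi~\cite{ef-83}. For a proof, cover $\RR^3$ by finitely
many cones with apex at the origin and angular diameter at most $\pi/3$.
Label each point $p$ of the set by the cones $K$ for which $p+K$ contains
another point of the set. If the set is large, two points $p\ne q$ have
the same label. Let $K$ contain $q-p$. Then $q+K$ contains a point
$q'\ne q$ of the set, and $\angle pqq'\ge2\pi/3$.

Consequently, at most $C_0n$ edges have $\alpha=\infty$ or $\beta=\infty$,
and we discard them. On the other edges both values lie in $[2^{-L},1]$.
We divide these edges into $\OO(L^2)$ classes of the form
$\alpha\in[a,2a)$, $\beta\in[a',2a')$ and keep the largest class.

For a blue vertex $b$, a set of diameter less than $a$ contains the red
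ends of at most $C_0$ edges of the class incident to $b$. Otherwise one of
these edges would have $\alpha<a$. So a ball of radius $2a/\eps$ contains
$\OO(1)$ such ends. The symmetric statement holds for red vertices.

Say that two edges of the class conflict if they share the blue end and
their red ends are within $2a/\eps$, or if they share the red end and
their blue ends are within $2a'/\eps$. Each edge has $\OO(1)$ conflicts, so
we can greedily select a constant fraction of the class without conflicts.
Let $H$ consist of the selected edges. Lemma~\ref{le:path} applies to each
of its paths with three edges.
\end{proof}

A \emph{spiral} is a walk $r''b'rbr'b''$ with $r'\ne r$, $b'\ne b$,
\[
  \|r''-r'\|\le\eps\|r'-r\| \qquad\text{and}\qquad
  \|b''-b'\|\le\eps\|b'-b\| .
\]
Its edges are $r''b'$, $rb'$, $rb$, $r'b$ and $r'b''$. We allow $r''=r'$
and $b''=b'$.

\begin{lemma}\label{le:spiral}
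The graph $H$ of Lemma~\ref{le:subgraph} contains no spiral.
\end{lemma}

\begin{proof}
Suppose that it does, and set
\[
  \xi=r'-r,\qquad \zeta=b'-b,\qquad \xi'=r''-r',\qquad \zeta'=b''-b'.
\]
Let $x=\|\xi\|$ and $y=\|\zeta\|$. Then $x,y\le\eps$,
$\|\xi'\|\le\eps x$ and $\|\zeta'\|\le\eps y$. On each edge $F$ is at most
$\eps x^2y^2$. Applying \eqref{eq:path} to the paths $r'brb'$, $r''b'rb$
and $rbr'b''$, we see that $F(r',b')$, $F(r'',b)$ and $F(r,b'')$ are all
$\OO(x^2y^2)$. By \eqref{eq:four},
\begin{equation}\label{eq:three}
  |\ip{\xi}{\zeta}|,\quad |\ip{\xi'}{\zeta}|,\quad |\ip{\xi}{\zeta'}|
  \quad\text{are all}\quad \OO(x^2y^2).
\end{equation}
Since $F(r'',b'')\ge0$, the lower bound in \eqref{eq:path} gives
\begin{equation}\label{eq:large}
\begin{split}
  -2\ip{\xi'}{\zeta'}&=F(r'',b'')-F(r'',b')-F(r',b'')+F(r',b')\\
  &\ge\bigl(\tfrac13-2\eps\bigr)x^2y^2 .
\end{split}
\end{equation}
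We will contradict this by showing that
$|\ip{\xi'}{\zeta'}|=\OO(\eps x^2y^2)$.

Take orthonormal coordinates in which the third axis has direction $b-r$
and $\zeta_1=0$. By \eqref{eq:vertical} we have $|\xi_3|=\OO(x^2)$ and
$|\zeta_3|=\OO(y^2)$, so $|\zeta_2|\ge y/2$. The identity
\[
  2\ip{\xi'}{b-r}=\|\xi+\xi'\|^2-\|\xi\|^2-F(r'',b)+F(r',b)
\]
shows that $|\xi'_3|=\OO(\eps x^2)$. Symmetrically,
$|\zeta'_3|=\OO(\eps y^2)$.

The first two bounds in \eqref{eq:three} now give $|\xi_2|=\OO(x^2y)$ and
$|\xi'_2|=\OO(x^2y)$. In particular $|\xi_1|\ge x/2$, and then the third
bound gives $|\zeta'_1|=\OO(xy^2)$. Using also $|\xi'_1|\le\eps x$ and
$|\zeta'_2|\le\eps y$, we obtain
\[
  |\ip{\xi'}{\zeta'}|
  \le \eps x\cdot\OO(xy^2)+\OO(x^2y)\cdot\eps y+\OO(\eps^2x^2y^2)
  =\OO(\eps x^2y^2).
\]
For small $\eps$ this contradicts \eqref{eq:large}.
\end{proof}

\begin{lemma}\label{le:count}
A subgraph $H$ of $G$ without spirals has at most $nL^{\OO(1)}$ edges.
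\end{lemma}

\begin{proof}
In this proof all neighbours are taken in $H$, and $E=E(H)$. We arrange
the neighbours of each vertex in binary trees of height $h$, to be chosen
later, and charge the edges to these trees.

\emph{Trees.} We use the standard ring separator argument; see for
example~\cite{ah-12}. There is an integer constant $C_1$ such that any set
of at least $C_1m$ points contains disjoint subsets $A$ and $A'$, of $m$
points each, with
\begin{equation}\label{eq:ring}
  \diam(A)\le\tfrac{\eps}{3}\dist(A,A').
\end{equation}
This is trivial for $m=1$. For $m>1$, take a smallest ball containing at
least $m$ points of the set, let $\rho$ be its radius, and let $A$ consist
of $m$ of those points. The concentric ball of radius $(1+6/\eps)\rho$ can
be covered by $C_1-1$ balls of radius $\rho/2$, for a suitable $C_1$. Each
of them contains fewer than $m$ points, so we can choose $A'$ outside the
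concentric ball.

By recursion, any $C_1^h$ points include $2^h$ points that form the leaves
of a complete binary tree with the following property. Each internal node
has an \emph{inner} child and an \emph{outer} child, whose respective sets
of leaves $A$ and $A'$ satisfy \eqref{eq:ring}. We call $A$ a \emph{side
set} of each leaf in $A'$. From the neighbours of each vertex we extract
disjoint trees of this kind until fewer than $C_1^h$ neighbours remain.
There are at most $2|E|/2^h$ trees in total.

Call an edge $rb$ \emph{typical} if $r$ is a leaf with at least $h/4$ side
sets in a tree of $b$, and $b$ is a leaf with at least $h/4$ side sets in
a tree of $r$. The number of side sets of a uniformly random leaf is
binomial with parameters $h$ and $1/2$. By Hoeffding's inequality it is
below $h/4$ with probability at most $e^{-h/8}\le2^{-h/8}$. Hence at most
$nC_1^h+2\cdot2^{-h/8}|E|$ edges are not typical.

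\emph{Cells.} For each vertex $z$, partition the region
$\{p\in\RR^3: 2^{-L}\le\|p-z\|\le1\}$ into at most $T=\OO(L)$ cells $\tau$
with $\diam(\tau)\le\frac{\eps}{3}\dist(z,\tau)$. This takes $\OO(1)$
cells for each doubling of the distance to $z$. For a cell $\tau$ of $z$,
let $N(z,\tau)$ be the set of neighbours of $z$ that have a neighbour in
$\tau$.

Fix a typical edge $rb$ and the two trees in its definition. A side set
$X$ of $r$ consists of other neighbours of $b$, so it meets some cell
$\tau(X)$ of $r$. Note that $b\in N(r,\tau(X))$. For all $r'\in X$ and
$r''\in\tau(X)$ we have
\[
  \|r''-r'\|\le\diam(X)+\diam(\tau(X))
  \le\Bigl(\tfrac{\eps}{3}+\tfrac{\eps}{3}\bigl(1+\tfrac{\eps}{3}\bigr)\Bigr)\|r'-r\|
  \le\eps\|r'-r\|.
\]
In the same way we choose a cell $\tau(Y)$ of $b$ for each side set $Y$ of
$b$. For every pair $X,Y$ at least one of the following holds:
\begin{equation}\label{eq:miss}
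  Y\cap N(r,\tau(X))=\emptyset
  \qquad\text{or}\qquad
  X\cap N(b,\tau(Y))=\emptyset .
\end{equation}
Otherwise some $b'\in Y$ has a neighbour $r''\in\tau(X)$, and some
$r'\in X$ has a neighbour $b''\in\tau(Y)$. Then $r''b'rbr'b''$ is a
spiral.

\emph{Charging.} Suppose that the first alternative in \eqref{eq:miss}
holds for at least half of the pairs $X,Y$. Then there is an $X$ such that
at least $h/8$ side sets of $b$ are disjoint from $N(r,\tau(X))$. We
charge the edge $rb$ to the pair formed by the tree of $r$ containing $b$
and the cell $\tau(X)$. In the remaining case the second alternative holds
for at least half of the pairs, and we charge the edge symmetrically.

Consider a tree of a vertex $z$ and a cell $\tau$ of $z$ that receive some
charge. Walk down from the root, always choosing uniformly at random among
the children whose subtree has a leaf in $N(z,\tau)$. If the edge $zz'$ is
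charged to this tree and cell, then $z'\in N(z,\tau)$, and at least $h/8$
of the steps towards $z'$ are forced. So the walk ends at $z'$ with
probability at least $2^{-7h/8}$. Therefore at most $2^{7h/8}$ edges are
charged to this tree and cell. Summing over all trees and cells, and
adding the edges that are not typical, we get
\[
  |E|\le nC_1^h+2(T+1)\,2^{-h/8}\,|E| .
\]
For $h=8\lceil\log_2(4T+4)\rceil$ the last term is at most $|E|/2$, and so
$|E|\le2nC_1^h=nL^{\OO(1)}$.
\end{proof}

\begin{thm}\label{thm:sparse}
An $L$-tight graph with $n$ vertices has at most $nL^{\OO(1)}$ edges.
\end{thm}

\begin{proof}
The subgraph $H$ of Lemma~\ref{le:subgraph} has no spiral by
Lemma~\ref{le:spiral}, so Lemma~\ref{le:count} bounds its size.
\end{proof}

The bound of $\OO(n\polylog\Phi)$ on the number of bichromatic closest
pairs is a special case. Scale so that these pairs have length $1$, and
take a grid of side $\eps/2$. Each grid cube has closest pairs with
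$\OO(1)$ other cubes. The closest pairs between the red points of one cube
and the blue points of another form an $\OO(\log\Phi)$-tight graph, with
$\delta=\theta=1/\Phi$.

\section{Searching among unit balls}
\label{sec:search}

We now turn to the following problem: for each blue point, find a red
point within distance $1$ or report that there is none. For the moment we
assume that the red points lie in a cube $I_0$ and the blue points in a
cube $J_0$, both of side $\eps/2$. We also assume that distinct points are
at distance at least $2^{-\ell}$, where $\ell\ge2$ is an integer. We
describe the queries first, and then the algorithm and its analysis.

\subsection{Relaxed queries}

We subdivide $I_0$ and $J_0$ as in an octree, using half-open cubes. A
cube of \emph{level} $i$ has side $\sigma_i=2^{-i}\eps/2$ and has eight
children of level $i+1$. A cube of level at least $\ell$ contains at most
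one point. The letters $I$ and $J$ denote subcubes of $I_0$ and $J_0$,
respectively. The \emph{rank} of $(I,J)$ is the sum of the two levels. We
set
\[
  \eta_k=4^{-k}(\eps/2)^4,\qquad\text{so that}\qquad
  \sigma_i^2\sigma_j^2=\eta_{i+j}.
\]
Let $o$ and $o'$ be the centres of $I$ and $J$, let $t\in[3/4,1]$, and put
$m=t+\|o-o'\|^2$. We call $(r,b)\in I\times J$ a \emph{$t$-candidate} of
$(I,J)$ if
\[
  \|r-b\|^2\le t+\frac{\|r-o\|^2\,\|b-o'\|^2}{m}.
\]
If the levels are $i$ and $j$, the fraction is at most
$\frac34\sigma_i^2\cdot\frac34\sigma_j^2/m\le\eta_{i+j}$. Thus, when
$(I,J)$ has rank at least $k$,
\begin{equation}\label{eq:sandwich}
  \|r-b\|^2\le t \ \Longrightarrow\ (r,b)\text{ is a $t$-candidate}
  \ \Longrightarrow\ \|r-b\|^2\le t+\eta_k .
\end{equation}
The usual lifting turns the exact distance test into a halfspace test in
$\RR^4$. The added term is chosen so that one dimension disappears, which
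lets us use the following data structure.

\begin{thm}[Chan~\cite{chan-10,chan-20}]\label{thm:chan}
A set of at most $n$ points in $\RR^3$ can be maintained
deterministically under insertions and deletions, in $\OO(\log^4n)$
amortized time per update, so that a point extreme in a query direction
can be found in $\OO(\log^2n)$ time.\qed
\end{thm}

\begin{lemma}\label{le:query}
Fix $I$, $J$ and $t$. A set $S\subset I$ of at most $n$ points can be
maintained under insertions and deletions so that, given $b\in J$, we can
find $r\in S$ such that $(r,b)$ is a $t$-candidate, or report that none
exists. Each operation takes $\OO(\log^4n)$ amortized time.
\end{lemma}

\begin{proof}
Expanding both sides shows that
\[
  \|r-b\|^2+\|o-o'\|^2=\|r-o\|^2+\|b-o'\|^2-2\ip{r-o'}{b-o}.
\]
It follows that
\begin{multline*}
  \|r-b\|^2-t-\frac{\|r-o\|^2\|b-o'\|^2}{m}\\
  =-2\ip{r-o'}{b-o}-\frac{(m-\|r-o\|^2)(m-\|b-o'\|^2)}{m}.
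\end{multline*}
Since $m-\|r-o\|^2>0$, the pair $(r,b)$ is a $t$-candidate if and only if
\[
  \ip{r^*}{b-o}\ge-\frac{m-\|b-o'\|^2}{2m},
  \qquad\text{where } r^*=\frac{r-o'}{m-\|r-o\|^2}.
\]
We store the points $r^*$ in the structure of Theorem~\ref{thm:chan}. To
answer a query, we test a point that is extreme in direction $b-o$.
\end{proof}

\subsection{Algorithm}

Each point looks at the points of the other colour with its own
resolution. For a red point $r$ we keep a set $\cut[r]$ of cubes that
partition $J_0$. For a blue point $b$ we keep a set $\cut[b]$ of cubes
that partition $I_0$. The \emph{block} $(I,J)$ is the product of the sets
\[
  R(I,J)=\{r\in R\cap I: J\in\cut[r]\},\qquad
  B(I,J)=\{b\in B\cap J: I\in\cut[b]\}.
\]
Empty blocks are ignored. A pair $(r,b)\in R\times B$ lies in exactly one
block: $I$ is the cube of $\cut[b]$ containing $r$, and $J$ is the cube of
$\cut[r]$ containing $b$. The rank of the pair is the rank of that block.
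We only ever refine the partitions, so ranks never decrease.

We proceed in rounds. In round $k$ we first delete the blue points for
which a relaxed query certifies a red point within distance $1$. Then, in
each block of rank $k$, we compute a maximal matching among the
$1$-candidates and refine the partitions of the matched points. The
matching is built by querying and deleting, as in the work of Efrat, Itai
and Katz~\cite{eik-01}. The answer for $b$ is stored in $\pi[b]$. The
pseudocode is in Figure~\ref{fig:algo}.

\begin{figure}[htb]
\centering
\fbox{\begin{minipage}{.95\hsize}\small
\begin{tabbing}
00\quad\=\quad\=\quad\=\quad\=\quad\=\kill
\textsc{NearRedPoints}$(R,B)$\\
1\>\textbf{for} $r\in R$: $\cut[r]\gets\{J_0\}$\\
2\>\textbf{for} $b\in B$: $\cut[b]\gets\{I_0\}$ and $\pi[b]\gets\textsc{nil}$\\
3\>\textbf{for} $k=0,1,\dots,2\ell-1$\\
4\>\>\textbf{for} each block $(I,J)$ of rank at least $k$ and each $b\in B(I,J)$\\
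5\>\>\>\textbf{if} $(r,b)$ is a $(1-2\eta_k)$-candidate of $(I,J)$ for some $r\in R(I,J)$\\
6\>\>\>\>$\pi[b]\gets r$ and delete $b$ from $B$\\
7\>\>$M\gets\emptyset$\\
8\>\>\textbf{for} each block $(I,J)$ of rank exactly $k$\\
9\>\>\>$S\gets R(I,J)$\\
10\>\>\>\textbf{for} $b\in B(I,J)$\\
11\>\>\>\>\textbf{if} $(r,b)$ is a $1$-candidate of $(I,J)$ for some $r\in S$\\
12\>\>\>\>\>delete one such $r$ from $S$ and add $(r,b,I,J)$ to $M$\\
13\>\>\textbf{for} $(r,b,I,J)\in M$\\
14\>\>\>replace $J$ by its children in $\cut[r]$, and $I$ by its children in $\cut[b]$\\
15\>\textbf{for} $b\in B$\\
16\>\>$r\gets$ a nearest red point among those with $(r,b)$ of rank at least $2\ell$\\
17\>\>\textbf{if} $r$ exists and $\|r-b\|\le1$: $\pi[b]\gets r$\\
18\>\textbf{return} $\pi[\cdot]$
\end{tabbing}
\end{minipage}}
\caption{Algorithm to find a red point within distance $1$ of each blue
point.}
\label{fig:algo}
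\end{figure}

It is important that only the matched points are refined, and not all the
points that occur in a candidate. The ends of a maximal matching cover
every candidate of the block, which is enough for correctness. At the same
time, a point is matched at most once in each block, so its partners lie
in different cubes. This will give property (T2). The deletions in line~6
will give property (T1).

\subsection{Correctness and Complexity}

We call a pair $(r,b)$ \emph{open} if $\|r-b\|\le1$ and $b$ has not been
deleted from $B$.

\begin{lemma}\label{le:correct}
After $k$ rounds, every open pair has rank at least $k$. At the end of the
algorithm, $\pi[b]\ne\textsc{nil}$ if and only if some red point is within
distance $1$ of $b$. In that case $\pi[b]$ is a nearest red point to $b$,
or $\|\pi[b]-b\|^2\le1-\eta_{2\ell}$.
\end{lemma}

\begin{proof}
The first claim is trivial for $k=0$. Suppose that it holds at the start
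of round $k$, and let $(r,b)$ be a pair that is open at line~7 and lies in
a block $(I,J)$ of rank exactly $k$. By \eqref{eq:sandwich} it is a
$1$-candidate. When line~11 is executed for $b$ in this block, either $r$
has already been matched in the block, or $r\in S$ and $b$ gets matched.
So line~14 replaces $J$ in $\cut[r]$ or $I$ in $\cut[b]$, and the rank of
$(r,b)$ increases. This proves the first claim.

If $\pi[b]$ is set in line~6 of round $k$, then \eqref{eq:sandwich} gives
$\|\pi[b]-b\|^2\le1-\eta_k\le1-\eta_{2\ell}$. If $b$ is never deleted, then
by the first claim line~16 considers all the red points within distance
$1$ of $b$.
\end{proof}

\begin{lemma}\label{le:matched}
In each round $|M|\le n\ell^{\OO(1)}$, where $n$ is the number of input
points.
\end{lemma}

\begin{proof}
Consider round $k$. We claim that at line~7 every pair of $R\times B$
satisfies
\begin{equation}\label{eq:empty}
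  \|r-b\|^2>1-2\eta_k .
\end{equation}
A pair of rank less than $k$ is not open by Lemma~\ref{le:correct}, so it
is at distance more than $1$. A pair of rank at least $k$ that violated
\eqref{eq:empty} would be a $(1-2\eta_k)$-candidate, and $b$ would have
been deleted in line~6.

Fix $i$ and $j$ with $i+j=k$. Consider the graph of the pairs $rb$ such
that $M$ contains a tuple $(r,b,I,J)$ with $I$ of level $i$ and $J$ of
level $j$. By \eqref{eq:sandwich} its edges satisfy
$\|r-b\|^2\le1+\eta_k$. A red point lies in one cube of level $i$ and is
matched at most once in each block. Thus its neighbours lie in distinct
cubes of level $j$. Likewise, the neighbours of a blue point lie in
distinct cubes of level $i$.

Classify the cubes of each of the two levels by their grid coordinates
modulo $1+1/\eps$. Distinct cubes of one class are at distance at least
$\delta=\sigma_i/\eps=2^{-i-1}$ on the red side, and at least
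$\theta=\sigma_j/\eps=2^{-j-1}$ on the blue side. Choosing one class on
each side splits the graph into $\OO(1)$ subgraphs, each satisfying (T2).

Now enlarge everything by the factor $(1-2\eta_k)^{-1/2}$, which lies
between $1$ and $1.1$. Property (T2) is preserved. The cubes $I_0$ and
$J_0$ still have diameter less than $\eps$, so (T1) holds by
\eqref{eq:empty}. On each edge we have
\[
  F\le\frac{3\eta_k}{1-2\eta_k}\le4\eta_k
   =4\eps^4\delta^2\theta^2\le\eps\delta^2\theta^2,
\]
which is (T3). So each subgraph is $2\ell$-tight, and has at most
$n\ell^{\OO(1)}$ edges by Theorem~\ref{thm:sparse}. There are at most
$2\ell$ choices of $(i,j)$.
\end{proof}

\begin{lemma}\label{le:time}
The algorithm \textsc{NearRedPoints} can be implemented in
$n\ell^{\OO(1)}$ time.
\end{lemma}

\begin{proof}
Since a cube of level $\ell$ contains at most one point, we have
$\log n=\OO(\ell)$. Each execution of line~14 increases the total size of
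the partitions by $14$. By Lemma~\ref{le:matched}, this total stays within
$n\ell^{\OO(1)}$ during the $2\ell$ rounds.

All the cubes in the partitions have level at most $2\ell$. An entry
$J\in\cut[r]$ therefore places $r$ in at most $2\ell+1$ blocks, one for
each level of $I$. The same holds for blue points. Thus
\[
  \sum_{(I,J)}\bigl(|R(I,J)|+|B(I,J)|\bigr)\le n\ell^{\OO(1)},
\]
where the sum is over the nonempty blocks. We can list these blocks from
scratch in $n\ell^{\OO(1)}$ time, by generating all memberships and sorting
them by the $\OO(\ell)$-bit names of their cubes. We do this before
lines~4, 8 and~15.

With Lemma~\ref{le:query}, lines~4--6 and~8--12 take $\OO(\log^4n)$ time
for each member of each block. So each round takes $n\ell^{\OO(1)}$ time.
Finally, in a block of rank at least $2\ell$ one of the two cubes has
level at least $\ell$, so one side of the block is a single point. Hence
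lines~15--17 can inspect all the pairs of these blocks in $n\ell^{\OO(1)}$
time.
\end{proof}

We can now remove the assumption that each colour lies in one small cube.

\begin{thm}\label{thm:search}
Let $R$ and $B$ be disjoint sets with $n$ points in total in $\RR^3$, and
suppose that all distances in $R\cup B$ lie in $[1,\Phi]$. Let
$\rho\in[1,\Phi]$ and $\ell=\lceil\log_2\Phi\rceil+1$. In
$\OO(n\polylog\Phi)$ time we can find all $b\in B$ that have a red point
within distance $\rho$, together with one such point $\pi[b]$. Moreover,
$\pi[b]$ is a nearest red point to $b$, or
$\|\pi[b]-b\|^2\le(1-\eta_{2\ell})\rho^2$.
\end{thm}

\begin{proof}
Scale by $1/\rho$, so that the threshold is $1$ and all distances lie in
$[2^{-\ell},\Phi]$. Locate the points in a grid of side $\eps/2$, using
$\OO(\ell)$ steps of binary search for each. For each ordered pair of grid
cubes $I_0,J_0$ within distance $1$, with red points in $I_0$ and blue
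points in $J_0$, run \textsc{NearRedPoints}$(R\cap I_0,B\cap J_0)$. For
each blue point keep the nearest of its answers. Each point takes part in
$\OO(1)$ calls, so the claims follow from Lemmas~\ref{le:correct}
and~\ref{le:time}.
\end{proof}

\section{Spanning trees and shortest paths}
\label{sec:trees}

We derive the remaining results from Theorem~\ref{thm:search}. After an
ordinary closest pair computation, which takes $\OO(n\log n)$ time, we can
scale $P$ so that all its distances lie in $[1,\Phi]$. The same is then
true of every subset of $P$. Note that $n=\OO(\Phi^3)$, so
$\log n=\OO(\log\Phi)$.

\begin{thm}\label{thm:bcp}
A bichromatic closest pair of $n$ points in $\RR^3$ with spread at most
$\Phi$ can be computed in $\OO(n\polylog\Phi)$ time.
\end{thm}

\begin{proof}
Let $d\in[1,\Phi]$ be the distance of a closest pair.
Theorem~\ref{thm:search} decides whether $d\le\rho$ for any given $\rho$.
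With $\OO(\ell)$ steps of bisection we find $\rho\in[1,\Phi]$ such that
$\rho-\eta_{2\ell}/2<d\le\rho$. Then $d^2>(1-\eta_{2\ell})\rho^2$, so for
this $\rho$ the second alternative in Theorem~\ref{thm:search} cannot
occur. One more call therefore returns a nearest red point for every blue
point that has one within distance $\rho$. The shortest of these pairs
has length $d$.
\end{proof}

The reduction from spanning trees to closest pairs is due to Agarwal et
al.~\cite{aesw-91}. We use a grid version of the later reduction of
Callahan and Kosaraju~\cite{ck-93}.

\begin{thm}\label{thm:emst}
A Euclidean minimum spanning tree of $n$ points in $\RR^3$ with spread at
most $\Phi$ can be computed in $\OO(n\polylog\Phi)$ time.
\end{thm}

\begin{proof}
For each power of two $\sigma\in[1/12,\Phi]$, locate the points in a grid
of side $\sigma$. For every two distinct nonempty cubes within distance
$12\sigma$, compute a closest pair with one point in each cube. Let $H$ be
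the graph formed by these pairs. Each point takes part in
$\OO(\log\Phi)$ instances of Theorem~\ref{thm:bcp}. So $H$ has
$\OO(n\log\Phi)$ edges and is built within the claimed time.

We show, by induction on $\|p-q\|$, that any two points $p,q$ are joined
in $H$ by a path whose edges have length at most $\|p-q\|$. This is
trivial for $p=q$. Otherwise choose $\sigma$ with
$6\sigma\le\|p-q\|<12\sigma$. The cubes containing $p$ and $q$ are
distinct and contribute to $H$ an edge $p'q'$ of length at most $\|p-q\|$,
with $p'$ in the cube of $p$ and $q'$ in the cube of $q$. Both $\|p-p'\|$
and $\|q-q'\|$ are at most $\sqrt3\,\sigma<\|p-q\|$, so the induction
hypothesis applies to them.

Thus, for every $t$, the edges of length at most $t$ define the same
connected components in $H$ as in the complete graph. Kruskal's algorithm
on $H$ therefore returns a minimum spanning tree of the complete graph.
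\end{proof}

For $\rho>0$, let $G_\rho(P)$ be the unweighted graph on $P$ in which two
points are adjacent when their distance is at most $\rho$. Up to scaling,
it is an intersection graph of unit balls. As in~\cite{cj-15}, we test the
candidates for each layer against the whole previous layer at once. The
candidates are selected with a grid, as done by Chan and
Skrepetos~\cite{cs-16}.

\begin{thm}\label{thm:bfs}
Let $P$ be a set of $n$ points in $\RR^3$ with spread at most $\Phi$, and
let $s\in P$. A shortest path tree from $s$ in $G_\rho(P)$ can be computed
in $\OO(n\polylog\Phi)$ time.
\end{thm}

\begin{proof}
We may assume that $\rho\in[1,\Phi]$, since otherwise the graph is
edgeless or complete. Take a grid of side $\rho/2$. The points in one cube
form a clique. Let $W_i$ be the set of points at graph distance $i$ from
$s$, so that $W_0=\{s\}$. Given $W_0,\dots,W_{i-1}$, apply
Theorem~\ref{thm:search} with $R=W_{i-1}$. As blue points, take the
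unvisited points in the cubes within distance $\rho$ of a cube that meets
$W_{i-1}$. The blue points that are reported form $W_i$, and $\pi[\cdot]$
gives their parents.

Each point is red at most once. Each cube meets at most two layers and is
within distance $\rho$ of $\OO(1)$ cubes, so each point is blue $\OO(1)$
times. The time bound follows.
\end{proof}

\section{Conclusions}

In three dimensions, minimum spanning trees, bichromatic closest pairs and
shortest paths in unweighted unit ball graphs can be computed in
near-linear time whenever the spread is at most quasi-polynomial. In
particular, a lower bound of $\Omega(n^{4/3})$ for unit ball emptiness can
hold only for inputs with extremely large spread.

For arbitrary real inputs we obtain approximations of high accuracy. Let
$0<\gamma<1$ and let $D$ be the diameter of $P$. Rounding the points to a
grid of side $\Theta(\gamma D/n)$ and merging duplicates gives spread
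$\OO(n/\gamma)$. The rounding changes the length of any spanning tree by
$\OO(\gamma D)$, and every spanning tree has length at least $D$. So
Theorem~\ref{thm:emst} yields a $(1+\gamma)$-approximate minimum spanning
tree in $\OO(n\polylog(n/\gamma))$ time.

The following questions remain open.
\begin{itemize}
\item Can the dependence on the spread be removed? It enters both in the
  depth of the octrees and in the number of scales in
  Lemmas~\ref{le:subgraph} and~\ref{le:count}.
\item Do $n$ points in $\RR^3$ always have $\OO(n)$ bichromatic closest
  pairs? A sharper version of Theorem~\ref{thm:sparse} would directly
  lower the exponent of the logarithm in all our running times.
\end{itemize}

\end{document}
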